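\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Wig}{\operatorname{Wig}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bg}{\bar\gamma}

\title{Weyl law for the Ruelle spectrum of contact Anosov flows\\ with overlapping bands}
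\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a contact Anosov vector field on a closed manifold of dimension $2d+1$. Faure and Tsujii showed that the Ruelle spectrum of $A=-X+V$ lies asymptotically in vertical bands, and that an isolated band obeys a Weyl law in long windows. We drop the assumption that a band is isolated. For every $V$, a unit window at height $b$ contains only $O(b^{d-c})$ resonances to the right of $\la D\ra+\varepsilon$, where $\la D\ra$ is the mean damping. For almost every $V$ the resonances equidistribute on the line $\Re z=\la D\ra$, with the Weyl density, in windows of any fixed length. This also holds for every $V$ whose first band is isolated. In dimension three we obtain the corresponding law for all the bands. As a consequence, a negatively curved oriented surface with the length spectrum of a hyperbolic surface is hyperbolic.
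\end{abstract}

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
\textbf{Loi de Weyl pour le spectre de Ruelle des flots d'Anosov de contact dont les bandes se chevauchent.}
Pour tout potentiel $V$, une fenêtre unité à hauteur $b$ ne contient que $O(b^{d-c})$ résonances de $-X+V$ à droite de $\la D\ra+\varepsilon$. Pour presque tout $V$, les résonances s'équirépartissent sur la droite $\Re z=\la D\ra$ avec la densité de Weyl, sans qu'aucune bande soit supposée isolée. En dimension trois, toutes les bandes sont traitées. On en déduit qu'une surface orientée à courbure négative ayant le spectre des longueurs d'une surface hyperbolique est hyperbolique.
\end{abstract}

\section{Introduction}

In this paper we count the Ruelle--Pollicott resonances of $A=-X+V$ at large imaginary part, where $X$ generates a contact Anosov flow on a manifold $M$ of dimension $2d+1$ and $V$ is a smooth potential.

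These resonances are the eigenvalues of $A$ in anisotropic spaces of distributions \cite{BL,FS}. Faure and Tsujii announced in \cite{FT13} that they lie asymptotically in bands $\mathbf B_k$. They also announced that an \emph{isolated} band contains $\asymp b^{d+\varepsilon}$ resonances with imaginary part in $[b,b+b^\varepsilon]$, and that an isolated first band concentrates on a line. Proofs appeared in \cite{FT17,FT24}. The strongest statements are those of \cite{FT24}: the Weyl law holds with its exact constant in windows whose length tends to infinity, and the resonances away from the line have density zero in such windows. Both statements require isolation, which fails as soon as the ergodic averages of the damping are spread out enough. Without isolation one has the upper bound $O(b^d)$ in unit windows of Datchev, Dyatlov and Zworski \cite{DDZ}. The only lower bound we know of is that of Jin and Zworski \cite{JZ}: in a wide strip, the number of resonances up to height $b$ is not $O(b^\delta)$ for any $\delta<1$.

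We improve these results in three ways. Theorem \ref{thm:A} holds for every potential, possibly matrix valued, and gives a power saving for the number of resonances to the right of the line of mean damping. Theorem \ref{thm:B} gives the Weyl law on that line in windows of \emph{fixed} length. It applies to every potential with an isolated first band and, with no condition on the bands, to almost every potential. If $\dim M=3$ it describes all the bands. Theorem \ref{thm:C} shows that the Weyl law is a sharp upper bound, in an integrated form, for every potential. We do not prove a lower bound for a \emph{prescribed} potential with overlapping bands, such as $V=0$ for a flow that is not pinched.

Recently Humbert \cite{Hum} deduced from \cite{FT24} that a strictly $\frac19$-pinched surface with the length spectrum of a hyperbolic surface is hyperbolic. Corollary \ref{cor:length} removes the pinching.

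The method is to compare the determinants attached to two potentials with the same mean, one of which has a gap between two bands. It combines several known ideas. Averaging the damping along the flow is due to Sjöstrand \cite{Sj}. Averaging up to logarithmic times and using large deviations is due to Anantharaman \cite{An}. Both concern the damped wave equation. The use of subharmonicity in a parameter to get generic lower bounds is due to Christiansen \cite{Ch}; see \cite{DV} for almost sure asymptotics in scattering theory and \cite{BN,Je} for Ruelle resonances of analytic maps. The weighted space and the absorbing operator follow \cite{FS,SZ,DDZ}. We need the resolvent bound of Faure and Tsujii in our own space, so we prove it again. That proof uses their Taylor expansion transverse to the trapped set, together with a two-microlocal defect measure in the sense of \cite{Fe}. Defect measures were used for related gaps in \cite{Dy,CG}.

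\section{Contact Anosov flow}

\begin{defn}
Let $M$ be a closed connected manifold of dimension $2d+1$ with a smooth contact form $\alpha$. Its Reeb field $X$, with flow $\phi_t$, is \textbf{contact Anosov} if there are an invariant splitting $\ker\alpha=E_u\oplus E_s$ and $C,\lambda>0$ such that $\|D\phi_t|_{E_s}\|+\|D\phi_{-t}|_{E_u}\|\le Ce^{-\lambda t}$ for $t\geq0$.
\end{defn}

The volume $dx=\frac1{d!}\alpha\wedge(d\alpha)^d$ is invariant and ergodic. We write $\la f\ra$ for the mean of a function $f$, and
\[
L_t(x)=D\phi_t(x)|_{E_u},\qquad
\chi=-\lim_{t\to\infty}\tfrac1t\la\log\|L_t^{-1}\|\ra,\qquad
\kappa=\frac{\Vol(M)}{(2\pi)^{d+1}}.
\]
Thus $\chi$ is the smallest positive Lyapunov exponent of the volume. Determinants of $L_t$ are taken in absolute value, with respect to a smooth metric. We will use the large deviation bound of Kifer \cite{Ki}: if $f$ is smooth and real, $\la f\ra=0$ and $\delta>0$, then for some $c>0$
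\begin{equation}\label{eq:LD}
\Vol\Big\{\Big|\frac1T\int_0^Tf\circ\phi_t\,dt\Big|\ge\delta\Big\}=O(e^{-cT}).
\end{equation}

\section{The transfer operator}

\begin{defn}
A \textbf{potential} is a smooth function $V$ on $M$ with values in complex square matrices. It is \textbf{real} if it takes values in $\R$. The \textbf{transfer operator} is $e^{tA}$, where $A=A_V=-X+V$. Its cocycle $C_t$ is defined by $(e^{tA}v)(\phi_tx)=C_t(x)v(x)$.
\end{defn}

The resolvent $(z-A)^{-1}:C^\infty\to\mathcal D'$ extends meromorphically from $\Re z\gg1$ to $\mathbb C$ \cite{BL,FS,DZ16}. Its poles $z_j$, repeated according to the rank of the residue, are the \textbf{resonances}. For $k\ge0$ put
\begin{align*}
\gamma_k^+&=\lim_{t\to\infty}\sup_x\tfrac1t\log\big(\|C_t\|\,(\det L_t)^{-1/2}\|L_t^{-1}\|^k\big),\\
\gamma_k^-&=\lim_{t\to\infty}\inf_x\tfrac1t\log\big(\|C_t^{-1}\|^{-1}(\det L_t)^{-1/2}\|L_t\|^{-k}\big),\\
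\bg_0&=\lim_{t\to\infty}\tfrac1t\big\la\log\big(\|C_t\|\,(\det L_t)^{-1/2}\big)\big\ra ,
\end{align*}
and $\gamma_{-1}^-=\bg_{-1}=+\infty$. The $k$-th \textbf{band} is $\mathbf B_k=[\gamma_k^-,\gamma_k^+]+i\R$. For $k\ge-1$ the $k$-th \textbf{gap} is the strip $\gamma_{k+1}^+<\Re z<\gamma_k^-$, which may be empty. The band $\mathbf B_k$ is \textbf{isolated} if the gaps $k-1$ and $k$ are both non-empty.

Let $V_0=\frac12\operatorname{div}X|_{E_u}$, a continuous function. For real $V$, the \textbf{damping function} is $D=V-V_0$, and $C_t(\det L_t)^{-1/2}=\exp\int_0^tD\circ\phi_s\,ds$. Hence $\bg_0=\la D\ra$, and we put
\[
\bg_k=\la D\ra-k\chi\qquad(k\geq0).
\]
On real potentials each $\gamma_k^\pm$ is $1$-Lipschitz for the sup norm. The following is the only result on bands that we use without proof.

\begin{thm}[Faure--Tsujii \cite{FT24}]\label{thm:FT}
\textbf{``Weyl law for isolated bands''.} Let $V$ be real and $\mathbf B_k$ isolated. For small $\varepsilon>0$,
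\[
\lim_{\ell\to\infty}\limsup_{b\to\infty}\Big|\frac{\sharp\{z_j\in[\gamma_k^--\varepsilon,\gamma_k^++\varepsilon]+i[b,b+\ell]\}}{\ell\,b^d}-\binom{k+d-1}{d-1}\kappa\Big|=0.
\]
\end{thm}

\section{Example of a hyperbolic surface with a potential}

For the geodesic flow of a closed hyperbolic surface $\mathcal S$ we have $d=\chi=1$, $V_0=\frac12$ and $\kappa=\operatorname{Area}(\mathcal S)/2\pi$. If $V=0$, the non-real resonances are $-\frac12-k\pm ir_l$, where $\frac14+r_l^2$ runs over the eigenvalues of the Laplacian larger than $\frac14$ \cite{FT13}. By Bérard's theorem \cite{Be}, each line carries $(\kappa\ell+o(1))b$ of them in a window $[b,b+\ell]$ of fixed length.

Now add a real potential $V$, and let $[v^-,v^+]$ be the range of its averages over invariant probability measures. Then $\gamma_k^\pm=v^\pm-\frac12-k$. If $v^+-v^-\geq1$, no band is isolated and Theorem \ref{thm:FT} says nothing. We will see that for almost every $V$ the asymptotic distribution is nevertheless that of $V=0$, translated by $\la V\ra$.

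\section{Weyl law for general contact Anosov flow}

\begin{thm}\label{thm:A}
\textbf{``Deviations to the right''.} For every potential $V$ and every $\varepsilon>0$ there is $c>0$ such that, as $b\to+\infty$,
\[
\sharp\{z_j:\ \Re z_j\ge\bg_0+\varepsilon,\ |\Im z_j-b|\le1\}=O(b^{d-c}).
\]
\end{thm}

Call $k\geq0$ \textbf{admissible} if $k=0$ or $d=1$. A real potential has \textbf{property $(W_k)$} if, for every continuous $\varphi$ with compact support in $\{\bg_{k+1}<\Re z<\bg_{k-1}\}$,
\[
\lim_{b\to+\infty}\ b^{-d}\sum_j\varphi(z_j-ib)=\kappa\int_\R\varphi(\bg_k+iy)\,dy.
\]
This contains both the concentration on the line $\Re z=\bg_k$ and the Weyl law in every window of fixed length.

\begin{thm}\label{thm:B}
\textbf{``Weyl law with overlapping bands''.} Let $k$ be admissible.
\begin{enumerate}
\item There are real potentials $V_*$ for which $\mathbf B_k$ is isolated. Each of them has property $(W_k)$.
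\item For such a $V_*$ and any real $f\in C^\infty(M)$, the potential $V_*+sf$ has property $(W_k)$ for all $s\in\R$ outside a set of Hausdorff dimension zero.
\item Let $(e_n)$ be real smooth functions with dense span in $C^0(M;\R)$ and $\sum_n\|e_n\|_{C^m}<\infty$ for all $m$. Let $V$ be any real potential. For almost every $a\in[-1,1]^{\mathbb N}$, with respect to the product of uniform measures, $V+\sum a_ne_n$ has property $(W_k)$. Moreover, for each compact interval $I\subset(\bg_{k+1},\bg_k)$ it has $O(b^{d-c})$ resonances in $I+i[b-1,b+1]$, for some $c>0$.
\end{enumerate}
\end{thm}

\begin{rem}
Every real potential lies on a line as in (2). Statement (3) says that $(W_k)$ is prevalent in $C^\infty(M;\R)$. In particular, for every contact Anosov flow and almost every $V$,
\[
\sharp\{z_j:\ |\Re z_j-\la D\ra|<\varepsilon,\ 0\le\Im z_j\le b\}\sim\frac{\kappa}{d+1}\,b^{d+1}\qquad(0<\varepsilon<\chi).
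\]
In dimension three, the limit distribution in the whole plane is almost surely $\kappa$ times the length measure on the union of the lines $\Re z=\la D\ra-k\chi$.
\end{rem}

\begin{thm}\label{thm:C}
\textbf{``Sharp upper bound''.} Let $V$ be any real potential. Let $\gamma>\bg_1$ if $d\geq2$, and let $\gamma$ be any real number if $d=1$. Then
\[
\limsup_{\ell\to\infty}\ \limsup_{b\to\infty}\ \frac1{\ell\,b^d}\sum_{b\le\Im z_j\le b+\ell}(\Re z_j-\gamma)_+\ \le\ \kappa\sum_{k\ge0}(\bg_k-\gamma)_+ .
\]
\end{thm}

By Theorem \ref{thm:B}, equality holds for almost every $V$.

\subsection*{Consequence for the length spectrum}

\begin{cor}\label{cor:length}
Let $\mathcal S$ be a closed oriented surface of negative curvature. Suppose that the lengths of its primitive closed geodesics, with multiplicities, are those of a closed oriented hyperbolic surface $\mathcal S_0$. Then $\mathcal S$ has constant curvature $-1$.
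\end{cor}

\begin{proof}
We follow the scheme of Humbert \cite{Hum}, but use the zeros of the Ruelle zeta function on $\Re z=\frac12$ in place of its poles on $\Re z=-\frac12$.

The two surfaces have the same Ruelle function $\zeta(z)=\prod(1-e^{-z\ell})$ and the same topological entropy, equal to $1$. We have $\zeta(z)=Z(z)/Z(z+1)$, where $Z$ is the Selberg function of $\mathcal S_0$. So $\zeta$ has $\asymp b^2$ zeros on $\frac12+i[1,b]$. By \cite[(3.1)]{DZ17}, the order of $\zeta$ at $z$ is $m_1(z)-m_0(z)-m_2(z)$. Here $m_j(z)\geq0$ is the multiplicity of $z$ as a resonance of minus the Lie derivative along the geodesic field $X$ of $\mathcal S$, acting on $j$-forms annihilated by $\iota_X$. Hence there are at least $cb^2$ resonances on $1$-forms in $\frac12+i[1,b]$.

The bundle of these $1$-forms is trivial of rank two, so the operator is $-X+V$ for a $2\times2$ potential. Its cocycle satisfies $\|C_t\|\asymp\|L_t\|$ for $t\geq 0$, so $\bg_0=\chi/2$. Theorem \ref{thm:A} forces $\chi\ge1$. By Pesin's formula $\chi$ is the Liouville entropy, which therefore equals the topological entropy. By Katok's theorem \cite{Ka} this happens only in constant curvature, and the curvature is $-1$ because the entropy is $1$.
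\end{proof}

\subsection*{Outline of the proof}

\paragraph{Determinants.} Put $h=1/b$. In Section \ref{sec:det} we construct subharmonic functions $U_h(V,\cdot)$ whose Riesz measures count the resonances near $ib$.

\paragraph{Comparison.} If $z$ lies in a gap of $V_*$, the resolvent of $A_{V_*}$ is bounded there (Section \ref{sec:gap}). A function $f$ of mean zero is cohomologous to a function that is small outside a set of volume $h^c$. We deduce in Section \ref{sec:comp} that $U_h(V_*+sf,z)\le U_h(V_*,z)+o(1)$, however large $f$ is.

\paragraph{Maximum principle.} The gaps of the potentials with a given mean cover the open strips between the lines $\Re z=\bg_k$. The inequality above is an equality at $s=0$. By subharmonicity in $s$, it is an asymptotic equality for almost every $s$ (Section \ref{sec:proofs}).

\section{Semiclassical determinants}\label{sec:det}

\subsection{Calculus}

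Write $\xi=-\omega\alpha+\eta\in T^*M$, with $\omega=-\xi(X)$ and $\eta\in N:=\{\eta:\eta(X)=0\}$. The lifted flow $\Phi_t$, with generator $\tilde X$, preserves $\omega$ and acts linearly on $N$. The form $d\alpha$ identifies $N$ equivariantly with $\ker\alpha$. So $N=N_+\oplus N_-$ with $N_+\simeq E_u$ and $N_-\simeq E_s$. The operator $P=ihX$ has symbol $\omega$, and $P-1=ih(X+ib)$. We use only charts $(q,p,t)$ in which $\alpha=dt+p\,dq$, so that $X=\partial_t$. We fix $\theta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$.

Let $0<h\le\tilde h^3$ and $\rho=(h/\tilde h)^{1/2}$. The parameter $\tilde h$ will be small and fixed. Consider the Hörmander metric $\rho^{-2}\la\xi\ra^{1/2}(dx^2+\la\xi\ra^{-2}d\xi^2)$, whose Planck function is $\tilde h\la\xi\ra^{-1/2}$. For a temperate weight $m$, its symbol class $S(m)$ is defined by
\[
|\partial_x^{\mathbf i}\partial_\xi^{\mathbf j}a|\le C_{\mathbf{ij}}\,m\,(\rho^{-1}\la\xi\ra^{1/4})^{|\mathbf i|+|\mathbf j|}\la\xi\ra^{-|\mathbf j|}.
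\]
Put $\Op(a)=\sum\psi_i\,a^w(x,hD)\,\psi_i$, with Weyl quantization in charts and $\sum\psi_i^2=1$. Let $\Psi(m)$ be the class of these operators, plus $O(h^\infty)$ smoothing operators. We use the following rules of the Weyl calculus \cite[\S\S18.4--18.6]{Ho}; see \cite{SZ,DDZ} for the version with two parameters. Let $a\in S(m)$, $a'\in S(m')$ and $G\in C^\infty(M)$.

\begin{itemize}
\item[(C1)] $\Psi(1)$ is bounded on $L^2$, and $\Op(a)\Op(a')-\Op(aa')\in\tilde h\Psi(mm'\la\xi\ra^{-1/2})$.
\item[(C2)] A change of chart changes a Weyl symbol by an element of $\rho S(m)$. For scalar $a$, the operators $G\Op(a)-\Op(Ga)$, $[G,\Op(a)]$ and $[X,\Op(a)]-\Op(\tilde Xa)$ belong to $\rho\Psi(m)$. Also $\Op(a)(P-1)-\Op((\omega-1)a)\in\rho\Psi(m\la\xi\ra^{1/4})$.
\end{itemize}
Each seminorm of a remainder is controlled by finitely many seminorms of the data. The first statement in (C2) holds because, in the Weyl kernel, a change of variables produces an error of order three in $x-x'$ in the phase and of order two in the amplitude. This costs $h^2\rho^{-3}\le\rho$. A commutator with a function costs $h\rho^{-1}\le\rho$. Commutation with $X=\partial_t$ is exact in each chart.

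If $a\in S(m)$ is real, $a\ge cm$ and $\tilde h$ is small, then $\Op(a)\Op(1/a)=1+E$, where $E$ has negative order and $\|E\|\leq\frac12$. So the symmetric operator $\Op(a)$ is bijective on $C^\infty$ and on $\mathcal D'$, with inverse $\Op(1/a)(1+E)^{-1}$. Conjugating by $\Op(\sqrt a)^{-1}$ gives G\aa rding's inequality: for small $\tilde h$, a symmetric element of $\Op(a)+\tilde h\Psi(m)$ is non-negative.

\subsection{The weighted space}

Put $\Lambda=(1+\omega^2+|\eta|^2/\rho^2)^{1/2}$ and $e=\Lambda^{1/4}-\la\omega\ra^{1/4}$. Choose $T_0$ with $\max_\pm|\Phi_{\pm T_0}\eta|\ge81|\eta|$ on $N$, and let
\[
g=\int_0^{T_0}\big(\Lambda^{1/4}\circ\Phi_{-t}-\Lambda^{1/4}\circ\Phi_t\big)dt,\qquad w=(g+\la g\ra)^r.
\]
As functions of $|\eta|$, the ratio $e/|\eta|^{1/4}$ increases and $e/|\eta|^2$ decreases. Hence $e\circ\Phi_t\asymp e$ for bounded $t$, and
\[
|g|\le Ce,\qquad\tilde Xg=2e-e\circ\Phi_{T_0}-e\circ\Phi_{-T_0}\le-e.
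\]
Integrating the last inequality over $t\in[0,\infty)$ gives $g\ge ce$ when $\eta\in N_-$.

Each $\partial_\xi$ applied to $\Lambda^{1/4}\circ\Phi_t$ costs a factor $(\rho\Lambda)^{-1}$, and each $\partial_x$ a factor $\la\xi\ra(\rho\Lambda)^{-1}$. Since $\la\xi\ra\le C\Lambda$, all derivatives of positive order of $g$ and of $\tilde Xg$ obey the bounds of $S(1)$. Therefore $\la g\ra$, $\la\tilde Xg\ra$ and $w$ are temperate weights belonging to their own classes. So is $\Lambda$, and $w^{\pm1}\le C\Lambda^{r/4}$. The function
\[
p_0:=-\tilde Xw/w=-r\tilde Xg/\la g\ra\geq0
\]
belongs to $S(1+p_0)$. It is at least $c_0r$ where $|\eta|\ge\rho\la\omega\ra$, with $c_0>0$ independent of $r$.

Fix $\beta\ge2$, which will bound all our potentials, and take $r$ with $c_0r\ge10\beta+2$. Let $\cW=\Op(w)$ and $\cH=\cW^{-1}L^2$, with norm $\|u\|=\|\cW u\|_{L^2}$. Smooth functions are dense in $\cH$. Operators in $\Psi(w)$ are bounded from $\cH$ to $L^2$, and operators in $\Psi(w^2)$ define bounded forms on $\cH$. Let $J=\Op(j)$ and $J'=\Op(j')$, where
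\[
j=C_1\,\theta(4\omega-4)\,\theta\Big(\frac{|\eta|}{2\rho}\Big),\qquad
j'=C_1\,w\,\big(1-\theta(8\omega-8)\big)\,\theta\Big(\frac{|\eta|}{\rho\la\omega\ra}\Big).
\]
We choose $C_1$ so that $j^2+j'^2\ge(5\beta+1)w^2$ where $|\eta|\le\rho\la\omega\ra$. Then $w^2(p_0-5\beta)+j^2+j'^2\ge\frac12w^2(1+p_0)$ everywhere. We have $\Re\la Xu,u\ra_\cH=-\Re\la[X,\cW]u,\cW u\ra_{L^2}$. So for small $\tilde h$ and smooth $u$, G\aa rding's inequality gives
\begin{equation}\label{eq:garding}
\Re\la Xu,u\ra_\cH\ge-\|u\|^2,\qquad
\Re\la Xu,u\ra_\cH+\|Ju\|_{L^2}^2+\|J'u\|_{L^2}^2\ge5\beta\|u\|^2.
\end{equation}

From now on $\tilde h$ is fixed and $h\to0$, so $\rho=O(h^{1/2})$. Let $J^*:L^2\to\cH$ be the adjoint of $J:\cH\to L^2$, and put $Q=J^*J$. Fix an integer $n_0$, large enough for the finitely many uses of (C2) below, and write $|G|_0=\|G\|_{C^{n_0}}$. By (C2), in operator norm,
\begin{equation}\label{eq:comm}
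G-\cW^{-1}G\cW,\quad[G,J],\quad[G,J^*],\quad[G,Q]\quad\text{are all}\quad O(\rho|G|_0).
\end{equation}
In particular, multiplication by $G$ on $\cH$ has norm at most $\|G\|_\infty+O(\rho|G|_0)$.

\subsection{The absorbed resolvent}

Call a potential $V$, which may depend on $h$, \textbf{tame} if $\|V\|_\infty\le\beta$ and $|V|_0\le h^{-1/8}$. By \eqref{eq:garding}, $e^{tA_V}$ then extends to a strongly continuous semigroup on $\cH$, of norm at most $e^{(\beta+2)t}$, and $C^\infty$ is a core for its generator. For $z\in\Omega:=\{|\Re z|<3\beta\}$ put
\[
R_V(z)=(z+ib-A_V)^{-1},\qquad\tilde R_V(z)=(z+ib-A_V+Q)^{-1}.
\]
All estimates below are uniform for tame $V$ and for $z$ in a compact subset of $\Omega$, once $h$ is small.

\begin{lem}\label{lem:abs}
$\tilde R_V(z)$ exists, and $\|\tilde R_V(z)\|\le1$. For scalar functions $G$, bounded and measurable in the first estimate and smooth in the second,
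\begin{equation}\label{eq:HS}
\|GJ\tilde R_V\|_\HS\le Ch^{-d/2}\|G\|_{L^2},\qquad
\|[G,J]\tilde R_V\|_\HS\le Ch^{-d/2}\rho|G|_0 .
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be smooth and $u'=(z+ib-A_V+Q)u$. Then $\|(X+ib)u\|\le\|u'\|+C\|u\|$. Since $j'/(\omega-1)\in S(w/\la\xi\ra)$, rule (C2) gives
\[
\|J'u\|_{L^2}\le C\|(P-1)u\|+C\rho\|u\|\le Ch\|u'\|+C\rho\|u\|.
\]
By \eqref{eq:garding}, $\Re\la u',u\ra_\cH\ge(\beta-o(1))\|u\|^2-\|J'u\|_{L^2}^2$. Hence $\|u\|\le\|u'\|$. The operator is invertible for $\Re z>\beta+2$ because $Q\ge0$. By continuity it is invertible on any given compact rectangle in $\Omega$ reaching that half-plane.

Next, suppose that $B$ and $[X,B]$ belong to $\Psi(\Lambda^{-n})$ for all $n$. We claim that
\begin{equation}\label{eq:bern}
\|Bu\|_{L^\infty}\le Ch^{-d/2}\big(\|u\|+\|(X+ib)u\|\big).
\end{equation}
The operators $hX$ and $\sqrt h\,Y$, for $Y$ a smooth section of $\ker\alpha$, belong to $\Psi(\Lambda)$. So for any product $Z$ of them, the $L^2$ norms of $ZBu$ and $Z(X+ib)Bu$ are bounded by $C(\|u\|+\|(X+ib)u\|)$. Take a chart centred at a given point. In it, $\partial_p$ and $\partial_q-p\,\partial_t$ lie in $\ker\alpha$, and
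\[
\sqrt h\,\partial_q=\sqrt h(\partial_q-p\,\partial_t)+(p/\sqrt h)\,hX.
\]
On the region $|(q,p)|\le\sqrt h$, $|t|\le c$, we therefore control all $L^2$ norms of $(\sqrt h\,\partial_{q,p})^{\mathbf i}\partial_t^{\,l}(e^{ibt}Bu)$ with $l\le1$. Rescaling the $2d$ variables $(q,p)$ and applying the Sobolev embedding gives \eqref{eq:bern}.

Apply \eqref{eq:bern} to $B=J$ and to $B=[G,J]/(\rho|G|_0)$. As $(X+ib)\tilde R_V$ is bounded, $B\tilde R_V$ maps $\cH$ to $L^\infty$ with norm $O(h^{-d/2})$. Its Hilbert--Schmidt norm is the $L^2$ norm of the function $x\mapsto\|u\mapsto B\tilde R_Vu(x)\|$, up to a constant depending on the matrix size. This gives \eqref{eq:HS}.
\end{proof}

Define, on $L^2$,
\[
K_V(z)=J\tilde R_V(z)J^*,\qquad U_h(V,z)=h^d\log|{\det}_2(1-K_V(z))|.
\]
Then $\|K_V\|_\HS\le Ch^{-d/2}$. We have $z+ib-A_V=(1-J^*J\tilde R_V)\tilde R_V^{-1}$, so $R_V$ is meromorphic, and
\[
(1-K_V)^{-1}=1+JR_VJ^*.
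\]
For large $\Re z$, $R_V$ is the Laplace transform of the transfer operator. By analytic continuation its poles are the numbers $z_j-ib$, with the same multiplicities. By the Birman--Schwinger principle these are the zeros of the determinant. Thus $U_h(V,\cdot)$ is subharmonic, and
\[
\frac1{2\pi}\Delta U_h(V,\cdot)=\mu_b^V:=b^{-d}\sum_j\delta_{z_j-ib}.
\]

Recall from \cite[Ch.~9]{Si} that $|\det_2(1-E)|\le\exp(\frac12\|E\|_\HS^2)$ and that
\[
{\det}_2((1-K)(1-E))={\det}_2(1-K)\,{\det}_2(1-E)\,e^{-\operatorname{tr}KE}.
\]
Take $E=(1-K)^{-1}(K'-K)$. If $K$ and $K'$ have Hilbert--Schmidt norms $O(h^{-d/2})$, we obtain
\begin{equation}\label{eq:det}
h^d\log\Big|\frac{\det_2(1-K')}{\det_2(1-K)}\Big|\le C\big(1+\|(1-K)^{-1}\|\big)^2\,h^{d/2}\|K'-K\|_\HS .
\end{equation}
In particular $U_h\le C$ everywhere. Also $U_h\ge-C$ for $\Re z\ge\beta+3$, where $\|R_V\|\le1$.

\section{The resolvent in the gaps}\label{sec:gap}

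\begin{prop}\label{prop:gap}
Let $V$ be independent of $h$, with $\|V\|_\infty\le\beta$. Let $k\ge-1$ and $r>4(k+1+d)$. Then $\|R_V(z)\|\le C$ for small $h$, uniformly on compact subsets of the intersection of $\Omega$ with the $k$-th gap of $V$.
\end{prop}

\begin{proof}
The operator $z+ib-A_V$ is Fredholm of index zero. If the claim fails, there are, along a sequence $h\to0$, smooth $u_h$ with $\|u_h\|=1$ and bounded $z_h$ such that
\[
\|(z_h+ib-A_V)u_h\|\to0,\qquad\Re z_h\to\gamma\in(\gamma_{k+1}^+,\gamma_k^-).
\]
Then $\|(P-1)u_h\|=O(h)$. Lemma \ref{lem:abs} gives $\|Ju_h\|_{L^2}\ge c>0$. We will show that $Ju_h\to0$.

\emph{Step 1: a defect functional.} Let $a(x,\zeta)$ be a smooth matrix function on $N$, of Schwartz class in the fibres. Put
\[
\Op_N(a)=\Op\big(\theta(4\omega-4)\,a(x,\eta/\sqrt h)\big).
\]
The operator $J$ is of this form. For $|\omega-1|\le\frac12$ we have $w\asymp w_1(x,\eta/\sqrt h)$, where $w_1$, obtained by setting $\omega=1$, does not depend on $h$. Since $g$ is Lipschitz in $\zeta$ and $g\ge ce$ on $N_-$,
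\begin{equation}\label{eq:w1}
w_1(x,\zeta')\le Cw_1(x,\zeta)\la\zeta-\zeta'\ra^{2r},\qquad w_1(x,\zeta)\ge c\la\zeta\ra^{r/4}\ \text{ for }\zeta\in N_-.
\end{equation}
Derivatives of $a$ in $x$ contribute $o(1)$ to the seminorms of the above symbol in $S(w^2)$. After extracting a subsequence, the limit $\nu(a)=\lim\la\Op_N(a)u_h,u_h\ra_{L^2}$ therefore exists for all $a$, and for some $n$
\begin{equation}\label{eq:nu}
|\nu(a)|\le C\max_{|\mathbf i|\le n}\ \sup_{x,\zeta}\ w_1^{-2}|\partial_\zeta^{\mathbf i}a|.
\end{equation}
So $\nu$ extends to symbols that are only continuous in $x$.

\emph{Step 2: positivity.} Let $\#$ be the Moyal product in the fibres of $N$, for the symplectic form induced by $d\alpha$. We claim that
\begin{equation}\label{eq:pos}
\|\Op_N(a)u_h\|_{L^2}^2\to\nu(a^*\#a).
\end{equation}
By density and (C2), it suffices to compose, in one chart, two symbols that do not depend on $x$. There $\eta=(\xi_q+\omega p,\,\xi_p)$. For fixed $\omega$ these are linear functions on phase space, whose Poisson brackets are $\omega$ times the canonical ones. The Weyl product of the two symbols is thus exactly their Moyal product in $\zeta=\eta/\sqrt h$, with Planck constant $\omega$. Replacing $\omega$ by $1$ changes the result by a symbol divisible by $\omega-1$. By (C2) and $\|(P-1)u_h\|=O(h)$, such a symbol contributes $o(1)$. This proves \eqref{eq:pos}, and it remains to show that $\nu=0$.

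\emph{Step 3: invariance.} In $\la[X,\Op_N(a)]u_h,u_h\ra_{L^2}$ substitute $Xu_h=(V-z_h-ib)u_h+o(1)$. The imaginary parts of $z_h+ib$ cancel, and (C2) gives $\nu(\tilde Xa+V^*a+aV-2\gamma a)=0$. Hence
\begin{equation}\label{eq:inv}
\nu(a)=\nu\big(e^{-2\gamma t}\,C_t^*\,(a\circ\Phi_t)\,C_t\big),\qquad t\in\R.
\end{equation}

\emph{Step 4: a seminorm.} The bundles $N_\pm$ are Lagrangian. Identify $N_-$ with the dual of $N_+$, so that $\#$ is the composition of Weyl operators on $L^2(N_+(x))$. Then $\Phi_t(y,\upsilon)=(L_ty,L_t^{-\mathsf T}\upsilon)$. Consider vector valued functions $v(x,y)$ on $N_+$ with compact support, smooth in $y$, whose $y$-derivatives are continuous. Let $\Wig(v,v')$ be the fibrewise Weyl symbol of the rank one operator $|v\ra\la v'|$.

We have $\Wig(v,v)=a^*\#a$ for $a=\Wig(v_0,v)$, where $v_0$ has norm one in each fibre. So $\nu(\Wig(v,v'))$ is a non-negative Hermitian form. Let $|v|_\nu$ be its seminorm. The symbols $\Wig(v,v')$ span a dense subspace, so by Cauchy--Schwarz it suffices to prove that $|v|_\nu=0$ for every $v$.

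By \eqref{eq:inv}, $|v|_\nu=|v_t|_\nu$, where $v_t(x,y)=e^{-\gamma t}(\det L_t)^{1/2}C_t^*\,v(\phi_tx,L_ty)$. For the fibrewise Fourier transform this reads
\begin{equation}\label{eq:vt}
\hat v_t(x,\upsilon)=e^{-\gamma t}(\det L_t)^{-1/2}C_t^*\,\hat v(\phi_tx,L_t^{-\mathsf T}\upsilon).
\end{equation}
Suppose that $v$ is supported in $|y|\le1$. Using a partition of unity and local orthonormal frames, write $v=(2\pi)^{-d}\int\hat v(x,\upsilon)\,\theta(|y|)e^{i\upsilon y}\,d\upsilon$. The Wigner function of $\theta(|y|)e^{i\upsilon y}$ is a fixed Schwartz function translated by $\upsilon\in N_-$. So \eqref{eq:w1} and \eqref{eq:nu} give
\begin{equation}\label{eq:sob}
|v|_\nu\le C\int\sup_x|\hat v(x,\upsilon)|\,\la\upsilon\ra^{-r/4}\,d\upsilon .
\end{equation}

\emph{Step 5: Taylor expansion.} Let $\pi v$ be the Taylor polynomial of degree $k$ of $\hat v$ at $\upsilon=0$, with $\pi v=0$ if $k=-1$. Suppose first that $\pi v=0$. Then $|\hat v|\le C|\upsilon|^{k+1}$, and $v_t$ is supported in $|y|\le1$ for large $t>0$. By \eqref{eq:vt}, \eqref{eq:sob} and the choice of $r$,
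\[
|v|_\nu=|v_t|_\nu\le Ce^{t(\gamma_{k+1}^+-\gamma+o(1))}\longrightarrow0.
\]
This settles the case $k=-1$. For $k\ge0$ it shows that $|v|_\nu$ depends only on $\pi v$. Choosing a continuous linear right inverse of $\pi$, we get $|v|_\nu\le C\|\pi v\|_\infty$. Now use \eqref{eq:vt} for negative times. Since $\gamma_i^-\ge\gamma_k^-$ for $i\le k$,
\[
|v|_\nu=|v_{-t}|_\nu\le C\|\pi v_{-t}\|_\infty\le Ce^{-t(\gamma_k^--\gamma-o(1))}\longrightarrow0.\qedhere
\]
\end{proof}

In what follows $r$ is large enough for Proposition \ref{prop:gap} to apply to the finitely many values of $k$ under consideration. Gaps are understood to be intersected with $\Omega$.

\section{Comparison of determinants}\label{sec:comp}

Let $V,V'$ be tame and $G$ a smooth scalar function. Put $F=XG+(z'-z+V-V')G$. A direct computation gives
\begin{equation}\label{eq:res}
G\tilde R_V(z)-\tilde R_{V'}(z')G=\tilde R_{V'}(z')\big(F+[Q,G]\big)\tilde R_V(z).
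\end{equation}
Together with \eqref{eq:comm} and \eqref{eq:HS}, this yields
\begin{equation}\label{eq:inter}
\|GK_V(z)-K_{V'}(z')G\|_\HS\le Ch^{-d/2}\big(\|F\|_\infty+\rho|F|_0+\rho|G|_0\big).
\end{equation}

\begin{prop}\label{prop:comp}
Let $\cK$ be a compact subset of a gap of a fixed potential $V_*$. Let $f$ be smooth and real with $\la f\ra=0$, and let $\|V_*\|_\infty+S\|f\|_\infty\le\beta$. For each small $\delta>0$ there are $c>0$ and a real function $f'$, depending on $h$, with the following properties for small $h$, $z\in\cK$ and complex $|s|\le S$.
\begin{enumerate}
\item $V_*+sf'$ is tame, $R_{V_*+sf'}(z)$ is bounded, and $|U_h(V_*+sf',z)-U_h(V_*,z)|\le C\delta$, with $C$ independent of $\delta$.
\item $U_h(V_*+sf,z)\le U_h(V_*+sf',z)+h^c$.
\item If $\Re z\ge\beta+3$, then also $U_h(V_*+sf,z)\ge U_h(V_*+sf',z)-h^c$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume $f\neq0$. Let $T=\epsilon\log(1/h)$ and
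\[
\bar f=\frac1T\int_0^Tf\circ\phi_t\,dt,\qquad\sigma=\frac1T\int_0^T(T-t)\,f\circ\phi_t\,dt .
\]
Then $X\sigma=\bar f-f$ and $|X\bar f|\le2\|f\|_\infty/T$. Put
\[
f'=\theta(\bar f/\delta)\bar f,\qquad f''=\bar f-f',\qquad
\psi=\Big(1+\exp\Big(-\frac{T(\bar f^2-\delta^2)}{8\|f\|_\infty^2}\Big)\Big)^{-1}.
\]
Then $|f'|\le2\delta$, $|f''|\le2\|f\|_\infty\psi$ and $|X\psi|\le\psi/2$. Where $|\bar f|\le\delta/2$, the function $\psi$ is exponentially small in $T$. So \eqref{eq:LD} gives $\|\psi\|_{L^2}=O(h^{c'})$ for some $0<c'\leq\frac14$. The $C^{n_0}$ norms of $\bar f,f',f'',\psi,X\psi$ and $e^{\pm s\sigma}$ are $O(e^{CT})$. We fix $\epsilon$ so small that they are at most $h^{-1/50}$.

By Proposition \ref{prop:gap}, \eqref{eq:comm} and a Neumann series, $R_{V_*+sf'}$ is bounded if $\delta$ is small. Then (1) follows from \eqref{eq:inter} with $G=1$ and from \eqref{eq:det}, used in both directions.

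Consider now
\[
K^1=e^{s\sigma}K_{V_*+sf}\,e^{-s\sigma},\qquad K^2=K_{V_*+s\bar f},\qquad K^3=K_{V_*+sf'} .
\]
The operators $K^1$ and $K_{V_*+sf}$ have the same determinant. For $G=e^{s\sigma}$, $V=V_*+sf$, $V'=V_*+s\bar f$ and $z'=z$, we have $F=0$. So \eqref{eq:inter} gives
\[
\|K^1-K^2\|_\HS\le h^{-d/2+1/4}.
\]

Write $\tilde R=\tilde R_{V_*+s\bar f}$. Then $K^2-K^3=sJ\tilde Rf''\tilde R_{V_*+sf'}J^*$, and we must estimate $J\tilde Rf''$. If $|G_1|\le G_2$, then $\|J\tilde R\,\cW^{-1}G_1\cW\|_\HS\le\|J\tilde R\,\cW^{-1}G_2\cW\|_\HS$. By \eqref{eq:comm} it follows that
\[
\|J\tilde RG_1\|_\HS\le\|J\tilde RG_2\|_\HS+Ch^{-d/2}\rho\,(|G_1|_0+|G_2|_0).
\]
By \eqref{eq:res},
\[
J\tilde R\psi=\psi J\tilde R+[J,\psi]\tilde R-J\tilde R\big(X\psi+[Q,\psi]\big)\tilde R .
\]
Using \eqref{eq:HS}, $\|\tilde R\|\le1$ and $|X\psi|\le\psi/2$, we obtain
\[
\|J\tilde R\psi\|_\HS\le Ch^{-d/2}\big(\|\psi\|_{L^2}+h^{1/4}\big)+\tfrac12\|J\tilde R\psi\|_\HS .
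\]
Thus $J\tilde R\psi$, then $J\tilde Rf''$, and finally $K^2-K^3$ have Hilbert--Schmidt norms $O(h^{-d/2+c'})$. Since $(1-K^3)^{-1}$ is bounded, \eqref{eq:det} with $K=K^3$ and $K'=K^1$ proves (2).

If $\Re z\ge\beta+3$, then $(1-K^2)^{-1}$ is bounded and $\|(1-K^1)^{-1}\|\le Ch^{-2/50}$. Apply \eqref{eq:det} to $(K,K')=(K^2,K^3)$ and to $(K,K')=(K^1,K^2)$. This proves (3).
\end{proof}

The next statement is what allows windows of fixed length.

\begin{prop}\label{prop:trans}
If $z$ lies in a gap of a fixed potential $V$ and $\tau\in\R$, then $U_h(V,z+i\tau)-U_h(V,z)\to0$.
\end{prop}

\begin{proof}
Let $\varepsilon>0$. We first construct a smooth function $G$ with
\[
|G|\le1,\qquad\|(X+i\tau)G\|_\infty\le\varepsilon,\qquad\|1-|G|^2\|_{L^2}\le\varepsilon .
\]
Let $\ell=2/\varepsilon$. A small transversal disc $\Sigma$ through a non-periodic point has return times at least $H$, with $H$ as large as we like. By ergodicity, $t(x)=\inf\{t\ge0:\phi_{-t}x\in\Sigma\}$ is finite almost everywhere. Put $G_1=e^{-i\tau t(x)}$. Outside a set of volume at most $\ell\Vol(M)/H$, we have $e^{i\tau t}G_1\circ\phi_t=G_1$ for all $t\in[0,\ell]$. Let $G_2$ be smooth and close to $G_1$ in $L^2$, with $|G_2|\le1$. For large $H$, the function $G=\frac1\ell\int_0^\ell e^{i\tau t}G_2\circ\phi_t\,dt$ has the required properties.

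Write $K=K_V(z)$, $K'=K_V(z+i\tau)$ and $\psi=1-|G|^2$. Then $|X\psi|\le2\varepsilon$. By \eqref{eq:inter}, for small $h$ both $GK-K'G$ and $\psi K'-K'\psi$ have Hilbert--Schmidt norms at most $C\varepsilon h^{-d/2}$. By \eqref{eq:HS} the same holds for $\psi K$ and $\psi K'$, hence for $K'\psi$. Choose a measurable $G_0$ with $|G_0|=1$ and $G=|G|G_0$. Since $|G_0-G|\le\psi$, we get
\[
\|G_0KG_0^{-1}-K'\|_\HS\le C\varepsilon h^{-d/2}.
\]
Multiplication by $G_0$ is unitary on $L^2$. By Proposition \ref{prop:gap}, $1-K$ and $1-K'$ have bounded inverses. So \eqref{eq:det} gives $|U_h(V,z+i\tau)-U_h(V,z)|\le C\varepsilon$ for small $h$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Potentials with a gap}

\begin{lem}\label{lem:ref}
\begin{enumerate}
\item Let $V$ be any potential and $\gamma>\bg_0$. There is a real smooth $f$ with $\la f\ra=0$ and $\gamma_0^+(V-f)<\gamma$.
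\item Let $V$ be real, $k$ admissible and $\bg_{k+1}<\gamma<\bg_k$. There is a real potential with the same mean as $V$ whose $k$-th gap contains $\gamma$.
\item For admissible $k$ there is a real potential, with any prescribed mean, for which $\mathbf B_k$ is isolated.
\end{enumerate}
In (1) and (2) the sup norms can be bounded independently of $\gamma$.
\end{lem}

\begin{proof}
The conditions on $\gamma_k^\pm$ are open in the sup norm, so it suffices to find continuous functions and then smooth them, keeping their means. Recall that a continuous subadditive cocycle satisfies $a_t\le\frac1T\int_0^ta_T\circ\phi_s\,ds+O_T(1)$.

(1) Take $a_t=\log(\|C_t\|(\det L_t)^{-1/2})$ and $f=(a_T-\la a_T\ra)/T$. Then $\gamma_0^+(V-f)\le\la a_T\ra/T$, which tends to $\bg_0$ as $T\to\infty$.

(2) Write $\gamma=\la D\ra-\vartheta\chi$, with $k<\vartheta<k+1$. If $d=1$, take the damping $D_*=\gamma+2\vartheta V_0$, which has mean $\la D\ra$. Then
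\[
\gamma_k^-\ge\gamma+(\vartheta-k)\lambda,\qquad\gamma_{k+1}^+\le\gamma-(k+1-\vartheta)\lambda .
\]
If $k=0$, put $l_T=-\frac1T\log\|L_T^{-1}\|$. For large $T$ we have $l_T\ge\lambda/2$ and $\vartheta':=\vartheta\chi/\la l_T\ra<1$. The damping $D_*=\gamma+\vartheta'l_T$ has mean $\la D\ra$. It gives $\gamma_0^-\ge\gamma+\vartheta'\lambda/2$ and, by subadditivity, $\gamma_1^+\le\gamma-(1-\vartheta')\lambda/2$.

(3) Take $D_*=2kV_0+\text{const}$. Then $\mathbf B_k$ is a line, at distance at least $\lambda$ from the neighbouring bands.
\end{proof}

We will use a standard consequence of the Riesz decomposition.
\begin{itemize}
\item[(R)] Let $v$ be subharmonic on a bounded domain, with $v\le\varepsilon$ and $v(z_0)\ge-\varepsilon$. On each compact subset, the $L^1$ norm of $v$ and the mass of $\Delta v$ are at most $C\varepsilon$. The constant depends only on the domain, the compact subset and $z_0$.
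\end{itemize}

\subsection{Proof of Theorem \ref{thm:A}}

Choose $f$ such that $V_*=V-f$ has $\gamma_0^+(V_*)<\bg_0+\varepsilon/2$, and take $\beta$ large. There are no resonances with real part larger than $\beta+2$. Apply Proposition \ref{prop:comp} with $s=1$ and
\[
\cK=[\bg_0+\varepsilon/2,\ \beta+\tfrac72]+i[-2,2].
\]
The function $U_h(V_*+f',\cdot)$ is harmonic in the interior of $\cK$. So $v=U_h(V,\cdot)-U_h(V_*+f',\cdot)$ is subharmonic there, with $\Delta v=2\pi\mu_b^V$. We have $v\le h^c$ and $v(\beta+3)\ge-h^c$. The theorem follows from (R). \qed

\subsection{Limits of the determinants}

Fix an admissible $k$ and a value of the mean. In this subsection all potentials are real and have that mean, so they share the numbers $\bg_j$. For $-1\le j\le k$ let
\[
\Omega_j=\Omega\cap\{\bg_{j+1}<\Re z<\bg_j\}.
\]
The definition of $\gamma_j^\pm$ shows that the $j$-th gap of any such potential is contained in $\Omega_j$.

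By Lemma \ref{lem:ref} there is a countable, uniformly bounded family of potentials whose gaps cover every $\Omega_j$. We include in it, for each $0\le j\le k$, a potential $V_j$ with $\mathbf B_j$ isolated. We also add the finitely many potentials that we wish to study, and take $\beta$ large.

The functions $U_h(V,\cdot)$ are locally bounded above, and locally bounded below for $\Re z\ge\beta+3$. By the compactness theorem for subharmonic functions \cite[Thm.~4.1.9]{Ho}, any sequence $b\to\infty$ has a subsequence along which, for every $V$ in the family, $U_h(V,\cdot)$ converges in $L^1_{\rm loc}(\Omega)$ to a subharmonic function $U(V,\cdot)$. Moreover
\begin{equation}\label{eq:hartogs}
\limsup U_h(V,z)\le U(V,z)\quad\text{for all }z,\qquad\mu_b^V\rightharpoonup\tfrac1{2\pi}\Delta U(V,\cdot).
\end{equation}

\begin{lem}\label{lem:lim}
There are affine functions $\cL_j$ of $\Re z$, $-1\le j\le k$, with the following properties.
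\begin{enumerate}
\item For every $V$ in the family, $U(V,\cdot)\le\cL_j$ on $\Omega_j$. If equality holds at one point, it holds on all of $\Omega_j$. This is the case if the $j$-th gap of $V$ is non-empty.
\item $\cL_j-\cL_{j-1}=2\pi\kappa(\bg_j-\Re z)$ for $0\le j\le k$.
\end{enumerate}
\end{lem}

\begin{proof}
In a gap of $V_*$, the functions $U_h(V_*,\cdot)$ are harmonic and converge locally uniformly. By Proposition \ref{prop:trans} the limit does not depend on $\Im z$, so it is affine in $\Re z$. Apply Proposition \ref{prop:comp} with $f=V-V_*$ and $s=1$, and let $\delta\to0$. We get $U(V,\cdot)\le U(V_*,\cdot)$ in that gap, for every $V$. Exchanging roles, the affine functions attached to two overlapping gaps coincide. Since the gaps cover the connected set $\Omega_j$, they define a single affine function $\cL_j$. The maximum principle then gives (1).

By (1), $U(V_j,\cdot)$ equals $\cL_j$ on $\Omega_j$ and $\cL_{j-1}$ on $\Omega_{j-1}$. Its Laplacian is a measure, so $\cL_j$ and $\cL_{j-1}$ agree on the line $\Re z=\bg_j$. Hence $\cL_j-\cL_{j-1}=2\pi m_j(\bg_j-\Re z)$ for some $m_j$. In the strip $\bg_{j+1}<\Re z<\bg_{j-1}$, the measures $\mu_b^{V_j}$ then converge to $m_j$ times the length measure of that line. Theorem \ref{thm:FT} gives $m_j=\kappa$, because the binomial coefficient equals $1$ for admissible $j$.
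\end{proof}

Consequently, $V$ has property $(W_k)$ as soon as, for every subsequence as above, $U(V,\cdot)$ equals $\cL_k$ at one point of $\Omega_k$ and $\cL_{k-1}$ at one point of $\Omega_{k-1}$.

\subsection{Proof of Theorem \ref{thm:B}}

Statement (1) follows from Lemmas \ref{lem:ref} and \ref{lem:lim}.

\emph{Proof of (2).} Adding a constant to a potential translates the resonances and the $\bg_j$ by the same amount, so we may assume $\la f\ra=0$. Fix $S_0>0$, and take $\beta$ large enough for all the potentials $V_*+sf$ with $|s|\le S_0$ and for Proposition \ref{prop:comp} with $S=4S_0$. Fix a point $z_0$ in a gap of $V_*$, a compact rectangle $\cK$ in that gap with $z_0$ in its interior, and a small $\delta$. We may assume that the exponent $c$ of Proposition \ref{prop:comp} is less than $1$. For large integers $b$, the function
\[
F_b(s)=\frac{\det_2(1-K_{V_*+sf}(z_0))}{\det_2(1-K_{V_*+sf'}(z_0))}
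\]
is holomorphic for $|s|<4S_0$. It satisfies $F_b(0)=1$ and $\log|F_b|\le b^{d-c}$. By Jensen's formula it has $O(b^{d-c})$ zeros in $|s|\le3S_0$. Divide by the Blaschke product of these zeros in that disc, and apply Harnack's inequality to the quotient. We find
\begin{equation}\label{eq:cartan}
\log|F_b(s)|\ge-Cb^{d-c/2}
\end{equation}
for all $|s|\le S_0$ outside the discs of radius $\exp(-b^{c/2})$ centred at the zeros. The series $\sum_bb^d\exp(-\varepsilon b^{c/2})$ converges for every $\varepsilon>0$. So the set of $s$ for which \eqref{eq:cartan} fails for infinitely many integers $b$ has Hausdorff dimension zero.

Remove these sets for a sequence $\delta\to0$ and for one point $z_0$ in each of the two gaps adjacent to $\mathbf B_k$. For the remaining real $s$, \eqref{eq:cartan} and Proposition \ref{prop:comp}(1) give
\[
\liminf_{b\in\mathbb N,\ b\to\infty}\big(U_h(V_*+sf,z_0)-U_h(V_*,z_0)\big)\ge0 .
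\]
By \eqref{eq:hartogs} and Lemma \ref{lem:lim}, every limit $U(V_*+sf,\cdot)$ equals $\cL_k$, respectively $\cL_{k-1}$, at the two chosen points. Hence the convergence in $(W_k)$ holds along the integers. It then holds along the reals, because the limit is invariant under vertical translations and the test functions $\varphi(\cdot-it)$, $0\le t\le1$, form a compact family. Letting $S_0\to\infty$ through the integers proves (2).

The same argument gives a further statement, which needs only one gap of $V_*$. Apply (R) to $U_h(V_*+sf,\cdot)-U_h(V_*+sf',\cdot)$, using \eqref{eq:cartan} at $z_0$. For $s$ outside a set of dimension zero, we obtain
\begin{equation}\label{eq:power}
\mu_b^{V_*+sf}(\cK')=O(b^{-c/2})\qquad(b\in\mathbb N)
\end{equation}
for each compact subset $\cK'$ of the interior of $\cK$.

\emph{Proof of (3).} Let $\mathcal O$ be the set of real potentials with $\mathbf B_k$ isolated. It is non-empty and open for the sup norm. If $n$ is large, then for every choice of $(a_m)_{m>n}$ the affine space
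\[
V+\sum_{m>n}a_me_m+\operatorname{span}(e_1,\dots,e_n)
\]
contains some $V_*\in\mathcal O$. By (2), the set where $(W_k)$ fails meets each line through $V_*$ in a null set. This set is Borel, since resonances depend continuously on the potential. Polar coordinates around $V_*$ and Fubini's theorem show that it is null in $(a_1,\dots,a_n)$, hence null in $a$.

For the last assertion, take rationals $\gamma<\gamma'$, and let $\mathcal O$ be the open set of real $V_*$ whose $k$-th gap contains $\la V_*\ra+[\gamma,\gamma']$. If it is non-empty, repeat the argument with \eqref{eq:power} in place of (2). By Lemma \ref{lem:ref}(2), the interiors of these countably many intervals, translated by the mean of the potential, cover $(\bg_{k+1},\bg_k)$. Finitely many of them cover $I$. \qed

\subsection{Proof of Theorem \ref{thm:C}}

Choose an admissible $k$ with $\gamma>\bg_{k+1}$. Consider any subsequence as above, with limit measure $\mu$, and put $v=U(V,\cdot)-\cL_{-1}$. The gap of index $-1$ is never empty. So Lemma \ref{lem:lim} gives $v=0$ for $\Re z>\bg_0$, and
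\[
v(z)\le E(\Re z):=2\pi\kappa\sum_{j\geq0}(\bg_j-\Re z)_+\qquad\text{for }\Re z>\bg_{k+1}.
\]
Fix $\gamma'\in(\bg_{k+1},\gamma)$. By (R), the $L^1$ norm of $v$ on $\{\Re z\geq\gamma',\ |\Im z-y|\le1\}$ is bounded independently of $y$ and of the subsequence.

Let $\varphi_1$ be the convolution of $t\mapsto(t-\gamma)_+$ with a narrow even bump function. Then $\varphi_1\ge(\cdot-\gamma)_+$, and $\varphi_1''\ge0$ is that bump centred at $\gamma$. Let $0\le\varphi_2\le1$ be equal to $1$ on $[0,\ell]$ and supported in $[-1,\ell+1]$, with $\varphi_2''$ bounded independently of $\ell$. Since $\Delta v=2\pi\mu$,
\[
2\pi\int\varphi_1(\Re z)\varphi_2(\Im z)\,d\mu=\int v\,(\varphi_1''\varphi_2+\varphi_1\varphi_2'')\le(\ell+2)\int E\varphi_1''+O(1).
\]
This bound does not depend on the subsequence. Divide by $2\pi\ell$, let $\ell\to\infty$, and then shrink the bump. The right-hand side tends to $E(\gamma)/2\pi$, as claimed. \qed

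\begin{thebibliography}{99}\small
\bibitem{An} N. Anantharaman, Spectral deviations for the damped wave equation, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{BN} O. Bandtlow, F. Naud, Lower bounds for the Ruelle spectrum of analytic expanding circle maps, \emph{Ergodic Theory Dynam. Systems} 39 (2019).
\bibitem{Be} P. Bérard, On the wave equation on a compact Riemannian manifold without conjugate points, \emph{Math. Z.} 155 (1977).
\bibitem{BL} O. Butterley, C. Liverani, Smooth Anosov flows: correlation spectra and stability, \emph{J. Mod. Dyn.} 1 (2007).
\bibitem{CG} M. Ceki\'c, C. Guillarmou, First band of Ruelle resonances for contact Anosov flows in dimension 3, \emph{Comm. Math. Phys.} 386 (2021).
\bibitem{Ch} T. Christiansen, Several complex variables and the distribution of resonances in potential scattering, \emph{Comm. Math. Phys.} 259 (2005).
\bibitem{DDZ} K. Datchev, S. Dyatlov, M. Zworski, Sharp polynomial bounds on the number of Pollicott--Ruelle resonances, \emph{Ergodic Theory Dynam. Systems} 34 (2014).
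\bibitem{DV} T.-C. Dinh, D.-V. Vu, Asymptotic number of scattering resonances for generic Schrödinger operators, \emph{Comm. Math. Phys.} 326 (2014).
\bibitem{Dy} S. Dyatlov, Spectral gaps for normally hyperbolic trapping, \emph{Ann. Inst. Fourier} 66 (2016).
\bibitem{DZ16} S. Dyatlov, M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, \emph{Ann. Sci. Éc. Norm. Supér.} 49 (2016).
\bibitem{DZ17} S. Dyatlov, M. Zworski, Ruelle zeta function at zero for surfaces, \emph{Invent. Math.} 210 (2017).
\bibitem{FS} F. Faure, J. Sjöstrand, Upper bound on the density of Ruelle resonances for Anosov flows, \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{FT13} F. Faure, M. Tsujii, Band structure of the Ruelle spectrum of contact Anosov flows, \emph{C. R. Math.} 351 (2013), 385--391.
\bibitem{FT17} F. Faure, M. Tsujii, The semiclassical zeta function for geodesic flows on negatively curved manifolds, \emph{Invent. Math.} 208 (2017).
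\bibitem{FT24} F. Faure, M. Tsujii, Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum, \emph{Commun. Amer. Math. Soc.} 4 (2024), 641--745.
\bibitem{Fe} C. Fermanian Kammerer, Mesures semi-classiques 2-microlocales, \emph{C. R. Acad. Sci. Paris} 331 (2000).
\bibitem{Ho} L. Hörmander, \emph{The Analysis of Linear Partial Differential Operators} I, III, Springer.
\bibitem{Hum} T. Humbert, Local unmarked length spectrum rigidity for hyperbolic surfaces, arXiv:2609.29188.
\bibitem{Je} M. Jézéquel, Distribution of Ruelle resonances for real-analytic Anosov diffeomorphisms, arXiv:2212.09881.
\bibitem{JZ} L. Jin, M. Zworski, A local trace formula for Anosov flows (with an appendix by F. Naud), \emph{Ann. Henri Poincaré} 18 (2017).
\bibitem{Ka} A. Katok, Entropy and closed geodesics, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem{Ki} Y. Kifer, Large deviations in dynamical systems and stochastic processes, \emph{Trans. Amer. Math. Soc.} 321 (1990).
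\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{Sj} J. Sjöstrand, Asymptotic distribution of eigenfrequencies for damped wave equations, \emph{Publ. Res. Inst. Math. Sci.} 36 (2000).
\bibitem{SZ} J. Sjöstrand, M. Zworski, Fractal upper bounds on the density of semiclassical resonances, \emph{Duke Math. J.} 137 (2007).
\end{thebibliography}

\end{document}
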